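\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{main}{Main Theorem}
\numberwithin{equation}{section}
\def\Q{\mathbb{Q}}\def\R{\mathbb{R}}\def\C{\mathbb{C}}\def\Z{\mathbb{Z}}
\def\A{\mathbb{A}}\def\W{\mathcal{W}}\def\sgn{\mathrm{sgn}}
\def\diag{\mathrm{diag}}\def\tP{\widetilde{\Pi}}

\begin{document}
\title{Converse theorems for $GL(4)$ with holomorphic twists}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We remove the twists by Maass forms from the converse theorem for $GL(4)$ over $\Q$. A tempered Euler product of degree four is automorphic as soon as its twists by Dirichlet characters and by holomorphic cusp forms have the expected analytic properties. The proof rests on a summation formula which carries functional equations from holomorphic forms of large weight to individual Maass forms. As an application, the Hasse--Weil conjecture implies the modularity of abelian surfaces with trivial endomorphism ring, in the same sense in which it implies the modularity of elliptic curves through Weil's converse theorem.
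\end{abstract}

\section*{Introduction}

For $GL(2)$ and $GL(3)$ over $\Q$, converse theorems need only twists by Dirichlet characters (\cite{Weil}, \cite{JL}, \cite{JPSS79}; see Miyazaki, Sato, Sugiyama and Ueno \cite{MSSU} for Maass forms of integral and half-integral weight). Since the twist of a motive by a character is again a motive, these theorems show that the Hasse--Weil conjecture implies automorphy in ranks two and three. In rank four the argument stops. The converse theorem of Cogdell and Piatetski-Shapiro \cite{CPS99} asks for twists by all cusp forms on $GL(2)$, and the Hasse--Weil conjecture says nothing about the twist by a general Maass form. We show that these twists are unnecessary.

{\bf 0.1}\quad
Let $\Pi=\otimes_v\Pi_v$ be an irreducible admissible generic representation of $GL_4(\A)$, not assumed to be automorphic. Throughout the paper we suppose that its central character is trivial on $\Q^\times$, that its Euler product converges absolutely in some half plane, and that $\Pi_\infty$ is tempered.

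For a cuspidal automorphic representation $\tau$ of $GL_1(\A)$ or $GL_2(\A)$, let $L(s,\Pi\times\tau)$ be the product of the local Rankin--Selberg factors over the finite places, and $\Lambda(s,\Pi\times\tau)$ the product over all places. The twist by $\tau$ is called {\it nice\/} if $\Lambda(s,\Pi\times\tau)$ and $\Lambda(s,\tP\times\tilde\tau)$ are entire, are bounded in vertical strips, and satisfy
\begin{equation}\label{FE}
\Lambda(s,\Pi\times\tau)=\varepsilon(s,\Pi\times\tau)\,\Lambda(1-s,\tP\times\tilde\tau).
\end{equation}
Consider three conditions.
\begin{enumerate}
\def\labelenumi{(\Roman{enumi})}
\item The twists by all Dirichlet characters are nice.
\item The twists by all holomorphic cuspidal newforms, of any weight $k\geq1$, level and character, are nice.
\item The twists by all other cuspidal representations of $GL_2(\A)$ are nice. We say that these representations are {\it of Maass type}.
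\end{enumerate}
By \cite{CPS99}, the three conditions together imply that $\Pi$ is cuspidal. We prove that (I) and (II) already give the meromorphic continuation and the functional equation of every twist of Maass type, with an explicit list of the possible poles (Theorem \ref{thm:transfer}). This leads to the following result (Theorem \ref{thm:converse}).

\begin{main}
Suppose that every $\Pi_v$ is tempered and that {\rm (I)} and {\rm (II)} hold. Then either $\Pi$ is a cuspidal automorphic representation, or it agrees at almost all places with $\pi_1\boxplus\pi_2$, where $\pi_1,\pi_2$ are cuspidal representations of $GL_2(\A)$ of Maass type.
\end{main}

The second alternative cannot be omitted, because such sums do satisfy (I) and (II). Without temperedness at the finite places, we obtain cuspidality from (I), (II) and the twists by Maass forms with at most seven Laplace eigenvalues (Theorem \ref{thm:seven}).

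All the twists in (I) and (II) come from Galois representations. Consequently an abelian surface $A/\Q$ is modular if the Hasse--Weil $L$-functions of $H^1(A)\otimes\chi$ and $H^1(A)\otimes\rho_f$ are nice for all characters $\chi$ and holomorphic newforms $f$. Similar statements hold for other pure motives of rank four and for four-dimensional Artin representations (\S 5).

{\bf 0.2}\quad
As in \cite{MSSU}, we regard functional equations as summation formulas with a variable test function. The failure of all the $GL(2)$-twisted functional equations is recorded by a linear form $K_\Pi$ on the Whittaker model of $\Pi$. It has an expansion of Kuznetsov type,
\[
K_\Pi(W)=\sum_\tau D_\tau(B_\tau).
\]
Here $B_\tau$ is the Bessel transform of a function $F_W(y,c)$ on $(\R^\times)^2$, and $D_\tau$ vanishes when the twist by $\tau$ is nice. The proof combines three facts.

First, (I) implies an identity $K_\Pi(W)=K_{\tP}(W^\dagger)$, in which $F_{W^\dagger}$ is a Hankel transform of $F_W$ in the variable $y$. Second, let $F_W$ be a non-oscillating bump at $y\approx-Y$, with $Y$ large. Its Bessel transforms at Maass forms are negligible, so (II) makes $K_\Pi(W)$ decay rapidly in $Y$. Third, $F_{W^\dagger}$ is then concentrated at $|y|\approx1/Y$. There the Bessel function of a Maass form of eigenvalue $\frac14-\nu^2$ behaves like a combination of $|y|^{1/2\pm\nu}$. Hence $K_{\tP}(W^\dagger)$ is asymptotically a sum of powers of $Y$, and every coefficient must vanish. This vanishing is the functional equation for the twist by an individual Maass form.

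{\bf 0.3}\quad
The functionals $U_j,V_i$ used below are those of Cogdell and Piatetski-Shapiro, and Lemma \ref{lem:constant} is a case of a result of Jacquet and Liu \cite{JLi}. For a cusp form on $GL(4)$, the identity behind the first fact corresponds to the spectral reciprocity formula of Blomer, Li and Miller \cite{BLM}, which rests on the balanced Voronoi formula of Miller and Zhou \cite{MZ}. We need it for the defect of a possibly non-automorphic $\Pi$ with arbitrary ramification, and derive it by exchange of roots (cf.\ \cite{GRS}). That non-oscillating test functions correspond to averages over holomorphic weights is familiar from Iwaniec, Luo and Sarnak \cite{ILS}.

Earlier reductions of the set of twists concern their rank or their ramification; see \cite{CPS99}, \cite{BK}, and for $GL(2)$ the recent papers \cite{LZ} and \cite{BLZ}. To our knowledge, the twists by Maass forms have not been removed before. We do not treat rank greater than four or other base fields. Nor do we decide whether (I) alone suffices for $GL(4)$, as conjectured in \cite[\S 8]{CPS99}.

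\subsubsection*{Notation}
We write $\A=\R\times\A_f$ for the adeles of $\Q$, and $[H]=H(\Q)\backslash H(\A)$. The part of $[GL_m]$ where $|\det|=1$ is $[GL_m]^1$. The character $\psi$ of $\Q\backslash\A$ has $\psi_\infty(x)=e^{2\pi ix}$. We put $d^\times y=dy/|y|$, and $\int_{(c)}$ is the integral over the vertical line with real part $c$.

In $GL_4$, let $e_1,\dots,e_4$ be the standard basis, $x_{ij}(t)=1+tE_{ij}$, $a(y)=\diag(y,1,1,1)$, and let $\sigma$ be the permutation matrix interchanging $e_1$ and $e_2$. We embed $GL_m$ in the upper left corner. The group of upper unitriangular matrices in $GL_m$ is $N_m$, and $\psi(n)=\psi(\sum n_{i,i+1})$.

Cuspidal representations used for twisting are normalized to have central character trivial on $\R_{>0}$. After a twist by $|\det|^{it}$, we assume the same of the central character $\omega_\Pi$ of $\Pi$.

\section{Preliminaries}

\subsection{Whittaker functions and zeta integrals}

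Let $\W=\W_\infty\otimes\W_f$ be the $\psi$-Whittaker model of $\Pi$, where $\W_\infty$ is the Fr\'echet space of smooth vectors. We write $gW$ for the right translate of $W$. Put $\iota(g)=J\,{}^tg^{-1}J^{-1}$, where $Je_i=(-1)^ie_{5-i}$. Then
\[
\iota(x_{ij}(t))=x_{5-j,5-i}\bigl((-1)^{i+j+1}t\bigr),
\]
and $W\mapsto W^\iota=W\circ\iota$ maps $\W$ onto the $\psi$-Whittaker model of $\tP$. Conditions (I) and (II) hold for $\Pi$ if and only if they hold for $\tP$.

Let $m=1$ or $2$, and let $W'$ be a $\bar\psi$-Whittaker function of a cuspidal representation $\tau$ of $GL_m(\A)$. Over $\Q_v$, $\A_f$ or $\A$ we have the zeta integral
\[
Z(s,W,W')=\int_{N_m\backslash GL_m}W(h)W'(h)|\det h|^{s-(4-m)/2}\,dh.
\]
The dual integral $Z^\vee(s,W,W')$, on the other side of the local functional equation, can be written in the same form with $W$ replaced by a function depending only on $W$. We recall the following facts from \cite{JPSS83}, \cite{Jac09} and \cite{CPS99}.
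\begin{itemize}
\item At each place, $Z(s,W,W')/L(s,\Pi_v\times\tau_v)$ is entire, and
\[
Z^\vee(s,W,W')=\gamma(s,\Pi_v\times\tau_v)\,Z(s,W,W')
\]
after continuation. (The usual sign is absorbed in $Z^\vee$.) At a finite place, the local $L$-factor is a finite sum of integrals $Z$.
\item At the real place, $Z/L$ is jointly continuous in $(W,W')$, locally uniformly in $s$, and $Z$ is bounded at infinity in vertical strips.
\item There is $C_0\geq2$, depending only on $\Pi$, such that for any bounded $W'$ the integrals $Z$ converge absolutely for $\Re(s)\geq C_0$, and the integrals $Z^\vee$ for $\Re(s)\leq1-C_0$.
\end{itemize}
We choose $C_0$ to serve for both $\Pi$ and $\tP$, and put $C=C_0+1$.

We also need another form of the local functional equation for $m=1$. For $W\in\W_\infty$ and $\chi\in\{1,\sgn\}$, put
\[
Z_1(z,W,\chi)=\int_{\R^\times}\int_\R W(a(y)x_{21}(x))\,\chi(y)|y|^{z-3/2}\,dx\,d^\times y.
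\]
This converges absolutely for large $\Re(z)$ and continues meromorphically, as a continuous linear form in $W$. Let $w_n$ be the antidiagonal permutation matrix of size $n$, $w_{4,1}=\diag(1,w_3)$, and $\widetilde W(g)=W(w_4{}^tg^{-1})$. Then (\cite[\S 2]{Jac09})
\begin{equation}\label{Z1}
Z_1(1-z,w_{4,1}\widetilde W,\chi)=\pm\gamma(z,\Pi_\infty\otimes\chi)\,Z_1(z,W,\chi).
\end{equation}
Here and below, $\pm$ denotes a sign depending only on the representations and sign characters involved. Its value will not matter.

\subsection{The converse theorem of Cogdell and Piatetski-Shapiro}

Let $P\subset GL_4$ consist of the matrices with last row $(0,0,0,1)$. Put
\[
U_4(W)=\sum_{\gamma\in N_4(\Q)\backslash P(\Q)}W(\gamma),\qquad V_1(W)=U_4(W^\iota).
\]
The sums converge absolutely, and uniformly when $W$ is translated by elements of a compact set. By the Banach--Steinhaus theorem they are continuous in $W_\infty$. Put $U_j(W)=U_4(gW)$ and $V_i(W)=V_1(g'W)$, where $g,g'$ are permutation matrices with $ge_j=e_4$ and $g'e_i=e_1$. Then $U_j$ is invariant under the stabilizer in $GL_4(\Q)$ of the $j$-th coordinate hyperplane, and $V_i$ under the stabilizer of $\Q e_i$. In particular $x_{ab}(\Q)$ fixes $U_j$ if $a\ne j$, and fixes $V_i$ if $b\neq i$.

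If a linear form $T$ is invariant under $R(\Q)$ for a unipotent group $R$, and $\theta$ is a character of $[R]$, we write
\[
T^{R,\theta}(W)=\int_{[R]}T(rW)\,\bar\theta(r)\,dr.
\]
Let $Y_1$ and $Y_2$ be the unipotent radicals of the standard parabolic subgroups of types $(2,1,1)$ and $(3,1)$.

Let $\varphi\in\tau$ have Whittaker function $W'_\varphi$. The integrals of $U_4^{Y_m,\psi}(hW)$ and $V_{m+1}^{Y_m,\psi}(hW)$ against $\varphi(h)|\det h|^{s-(4-m)/2}$ over $[GL_m]$ unfold to $Z(s,W,W'_\varphi)$ and $Z^\vee(s,W,W'_\varphi)$ in their half planes of convergence \cite{CPS99}. With compatible measures, Mellin inversion gives
\begin{multline}\label{defect}
\int_{[GL_m]^1}(U_4-V_{m+1})^{Y_m,\psi}(hW)\,\varphi(h)\,dh\\
=\frac1{2\pi i}\int_{(C)}Z(s,W,W'_\varphi)\,ds-\frac1{2\pi i}\int_{(1-C)}Z^\vee(s,W,W'_\varphi)\,ds.
\end{multline}
If the twist by $\tau$ is nice, the two integrands continue to the same entire function. It decays rapidly in vertical strips by the Phragm\'en--Lindel\"of principle, so \eqref{defect} vanishes. In particular,
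\begin{equation}\label{GL1}
\text{(I) implies}\quad (U_4-V_2)^{Y_1,\psi}=0.
\end{equation}

\begin{theorem}[\cite{CPS99}]\label{thm:CPS}
Let $\Sigma$ be a finite set of primes. Suppose that the twist by $\tau$ is nice for every cuspidal $\tau$ on $GL_1$ or $GL_2$ which is unramified at $\Sigma$. If $\Sigma$ is empty, then $\Pi$ is cuspidal automorphic. In general, $\Pi$ agrees outside $\Sigma$ with an automorphic representation.
\end{theorem}

\subsection{Bessel functions}

For $\tau$ of Maass type, write
\[
\tau_\infty=\chi_1\boxplus\chi_2,\qquad \chi_i=\sgn^{\eta_i}|\cdot|^{\nu_i},\qquad \nu_1=-\nu_2=\nu,\qquad \omega=\chi_1\chi_2 .
\]
We have $|\Re(\nu)|\leq7/64$ (\cite[Appendix 2]{Kim}). If $\nu=0$ then $\chi_1=\chi_2$, since $1\boxplus\sgn$ belongs to holomorphic forms of weight one. At a fixed level, the number of forms with $|\nu|\leq T$ is $O(1+T^2)$.

For $\eta\in\Z/2\Z$ put
\[
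G_\eta(u)=(2\pi)^{-u}\Gamma(u)\bigl(e^{\pi iu/2}+(-1)^\eta e^{-\pi iu/2}\bigr),
\]
so that Tate's factor is $\gamma(s,\chi_i)=G_{\eta_i}(1-s-\nu_i)$. The poles of $G_\eta$ are simple and lie at the non-positive integers congruent to $\eta$. It has no zero in $|\Re(u)|<1$. In vertical strips, away from the poles, $G_\eta(u)\ll(1+|u|)^{\Re(u)-1/2}$. For a function $f$ on $\R^\times$ we put
\[
\hat f(z,\chi)=\int_{\R^\times}f(y)\chi(y)|y|^{z-3/2}\,d^\times y .
\]

The Weyl element acts in the Kirillov model of $\tau_\infty$ by a kernel $j_\tau$ (\cite{CPS90}, \cite{Qi}). That is, if $y\mapsto W'(a(y))$ has compact support in $\R^\times$, then
\begin{equation}\label{kernel}
W'(a(y)\sigma)=\int_{\R^\times}j_\tau(yu)\,\omega(u)\,W'(a(u))\,d^\times u .
\end{equation}
The function $j_\tau$ is $|y|^{1/2}$ times a combination of classical Bessel functions of $4\pi|y|^{1/2}$, and $j_\tau(y)\ll_\tau1+|y|^{1/4}$. The local functional equation for $GL(2)$ says that, for $f\in C_c^\infty(\R^\times)$,
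\begin{multline}\label{parseval}
\int_{\R^\times}f(y)j_\tau(y)|y|^{s-2}d^\times y\\
=\frac{\pm1}{4\pi i}\sum_{\eta=0,1}(-1)^\eta\int_{(1/2)}G_{\eta+\eta_1}(u-\nu)G_{\eta+\eta_2}(u+\nu)\,\hat f(s-u,\omega\,\sgn^\eta)\,du .
\end{multline}
By truncation, \eqref{parseval} remains true for large $\Re(s)$ whenever the functions $\hat f(z,\chi)$ are holomorphic in a right half plane and decay rapidly in its vertical strips.

\section{Local functional equations for orbital integrals}

\subsection{Orbital integrals and Bessel transforms}

For $W\in\W_\infty$ and $y,c\in\R^\times$, put
\[
F_W(y,c)=\int_\R W\bigl(\diag(yc,c,1,1)\,\sigma\,x_{12}(x)\bigr)\,\bar\psi(x)\,dx .
\]
The integral converges because $W$ decays rapidly on $N_2\backslash GL_2(\R)$ when the determinant is fixed. We write $\hat F_W(z,\chi;c)$ for the transform $\hat f(z,\chi)$ of $f=F_W(\cdot,c)$.

\begin{lemma}\label{lem:exist}
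Every $F\in C_c^\infty(\R^\times\times\R^\times)$ equals $F_W$ for some $W\in\W_\infty$.
\end{lemma}

\begin{proof}
Take $\beta\in C_c^\infty(\R)$ with $\int\beta\bar\psi=1$. Define a function on the big cell of $GL_2(\R)$ by
\[
n\,\diag(yc,c)\,\sigma\,x_{12}(x)\longmapsto\psi(n)F(y,c)\beta(x),
\]
and extend it by zero. It is the restriction of an element of $C_c^\infty(N_3\backslash GL_3(\R),\psi)$. Every such element is the restriction of some $W\in\W_\infty$ by \cite[Proposition 5]{Jac10}.
\end{proof}

Let $\tau$ be of Maass type. Give the $\bar\psi$-Whittaker model of $\tau_\infty$ its invariant norm $\int|W'(a(y))|^2d^\times y$, and let $\{W'_k\}$ be an orthonormal basis, with $W'_k$ of weight $k$. Put
\[
B_\tau(s,W)=\sum_k\overline{W'_k(1)}\,Z(s,W,W'_k).
\]
The generator of $SO(2)$ can be moved from $W_k'$ to $W$ any number of times. Together with the continuity of $Z/L$, this shows that $Z(s,W,W'_k)/L(s,\Pi_\infty\times\tau_\infty)$ decays rapidly in $k$, locally uniformly in $s$. Hence $B_\tau$ is meromorphic on $\C$, and the same sum formed with $Z^\vee$ equals $\gamma(s,\Pi_\infty\times\tau_\infty)B_\tau(s,W)$.

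\begin{lemma}\label{lem:bessel}
For large $\Re(s)$,
\[
B_\tau(s,W)=\iint F_W(y,c)\,j_\tau(y)\,\omega(c)\,|y|^{s-2}|c|^{2s-2}\,d^\times y\,d^\times c .
\]
\end{lemma}

\begin{proof}
The function $v=\sum_kZ(s,W,W_k')\overline{W_k'}$ is continuous, and $B_\tau(s,W)=v(1)$. Let $W'$ have Kirillov function $\xi\in C_c^\infty(\R^\times)$. Then
\[
\int v(a(u))\,\xi(u)\,d^\times u=Z(s,W,W').
\]
Compute the right side on the big cell $h=\diag(yc,c)\sigma x_{12}(x)$, with the Haar measure $dh=|y|^{-1}dx\,d^\times y\,d^\times c$. By \eqref{kernel},
\[
W'(h)=\omega(c)\int j_\tau(yu)\,\omega(u)\,\bar\psi(xu)\,\xi(u)\,d^\times u .
\]
The resulting multiple integral converges absolutely for large $\Re(s)$. Indeed $j_\tau(yu)\ll1+|\det h|^{1/4}|c|^{-1/2}$, where $c$ is the lower left entry of $h$, and $|c|^{-1/2}$ is integrable on $O(2)$. Since $\xi$ is arbitrary, we obtain
\[
v(a(u))=\omega(u)\int W(h)\,\omega(c)\,j_\tau(yu)\,\bar\psi(xu)\,|\det h|^{s-1}dh,
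\]
both sides being continuous in $u$. Now put $u=1$.
\end{proof}

\subsection{The local functional equation}

\begin{lemma}\label{lem:LFE}
The function $\hat F_W(z,\chi;c)$ continues meromorphically in $z$ as a continuous linear form in $W$, and
\[
\omega_\Pi(c)\,\hat F_{W^\iota}(1-z,\chi;-c)=\pm\gamma(z,\Pi_\infty\otimes\chi)\,\hat F_{x_{32}(c)W}(z,\chi;c).
\]
\end{lemma}

\begin{proof}
Since $x_{21}(x)x_{13}(-1)=x_{13}(-1)x_{23}(-x)x_{21}(x)$, we have
\[
\hat F_W(z,\chi;1)=Z_1(z,x_{13}(-1)\sigma W,\chi).
\]
Apply \eqref{Z1} to the vector $x_{13}(-1)\sigma x_{32}(1)W$. We have the matrix identity
\begin{multline*}
w_4\,{}^t\bigl(a(y)x_{21}(x)w_{4,1}\bigr)^{-1}x_{13}(-1)\,\sigma\,x_{32}(1)\\
=x_{24}(-y)\,x_{23}(-x)\,\iota\bigl(\diag(y,-1,1,1)\,\sigma\,x_{12}(x)\bigr);
\end{multline*}
both sides send $e_1,e_2,e_3,e_4$ to $e_1$, $e_2$, $e_2-e_4/y$, $e_3-xe_4/y$. So the inner integral on the left of \eqref{Z1} is $F_{W^\iota}(-y,-1)$. This proves the lemma for $c=1$.

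For general $c$, replace $W$ by $d_cW$, where $d_c=\diag(c,c,1,1)$, and use $x_{32}(1)d_c=d_cx_{32}(c)$ and $\iota(d_c)=c^{-1}d_c$.
\end{proof}

\subsection{Matching vectors}

Let $S$ be the abelian group generated by $x_{12},x_{14},x_{32},x_{34}$, with the character $\theta(g)=\psi(g_{12}+g_{34})$. Let $k$ be $\R$ or $\A_f$, and let $\W_k$ be $\W_\infty$ or $\W_f$ accordingly. A {\it $\theta$-form\/} is a linear form $\delta$ on $\W_k$, continuous if $k=\R$, such that $\delta(gW)=\theta(g)\delta(W)$ for $g\in S(k)$. We shall use the relations
\begin{equation}\label{comm}
\begin{aligned}
x_{32}(r)x_{24}(t)&=x_{34}(rt)\,x_{24}(t)x_{32}(r),\\
x_{13}(t)x_{32}(r)&=x_{12}(rt)\,x_{32}(r)x_{13}(t).
\end{aligned}
\end{equation}
They imply that $\delta(x_{24}(t)W)$ and $\delta(x_{13}(t)W)$ are Schwartz--Bruhat functions of $t$. For $k=\A_f$ this holds because $W$ is fixed by $x_{32}(r)$ for small $r$. For $k=\R$, multiplication by $t$ amounts to differentiating $W$ along $x_{32}$, while the order of growth in $t$ is bounded independently of $W$.

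We say that $(W,W^*)$ is a {\it matching pair\/} if, for every $\theta$-form $\delta$,
\[
\int_k\delta(x_{24}(t)W)\,dt=\int_k\delta(x_{13}(t)W^*)\,dt .
\]
In that case we write $W^\dagger=(W^*)^\iota$, a Whittaker function for $\tP$.

\begin{lemma}\label{lem:match}
Every vector of $\W_k$ is the first member of a matching pair, and also the second member of a matching pair.
\end{lemma}

\begin{proof}
For a Schwartz--Bruhat function $\Phi$ put $\Phi*_{ij}W=\int\Phi(t)x_{ij}(t)W\,dt$ and $\Phi^\pm(t)=\int\Phi(r)\psi(\pm rt)\,dr$. By \eqref{comm},
\begin{align*}
\int\delta\bigl(x_{24}(t)(\Phi*_{32}W)\bigr)dt&=\delta(\Phi^-*_{24}W),\\
\int\delta\bigl(x_{13}(t)(\Phi*_{32}W)\bigr)dt&=\delta(\Phi^+*_{13}W).
\end{align*}
For any $(i,j)$, every vector is a finite sum of vectors $\Phi*_{ij}W$. This is clear for $\A_f$, and for $\R$ it is the theorem of Dixmier and Malliavin \cite{DM}. Given $W=\sum_a\Phi_a*_{32}W_a$, write $\sum_a\Phi_a^-*_{24}W_a=\sum_b\Theta_b^+*_{13}W_b^\circ$ and take $W^*=\sum_b\Theta_b*_{32}W_b^\circ$. The other direction is symmetric.
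\end{proof}

\begin{proposition}\label{prop:hankel}
For a matching pair in $\W_\infty$,
\[
\omega_\Pi(c)\,\hat F_{W^\dagger}(1-z,\chi;-c)=\pm\gamma(z,\Pi_\infty\otimes\chi)\,\hat F_W(z,\chi;c).
\]
\end{proposition}

\begin{proof}
Fix $c$, $\chi$ and a point $z$ which is not a pole, and put $\lambda(W)=\hat F_W(z,\chi;c)$. By the definition of $F_W$, the form $\lambda$ is invariant under $x_{14}$ and $x_{24}$. It transforms by $\psi(t)$ under $x_{12}(t)$ and $x_{34}(t)$, and by $\psi(ct)$ under $x_{13}(t)$.

As above, $\lambda(x_{32}(r)W)$ is a Schwartz function of $r$, and $\delta(W)=\int\lambda(x_{32}(r)W)\,dr$ is a $\theta$-form. By \eqref{comm} and Fourier inversion,
\begin{align*}
\int\delta(x_{24}(t)W)\,dt&=\int\!\!\int\psi(rt)\lambda(x_{32}(r)W)\,dr\,dt=\lambda(W),\\
\int\delta(x_{13}(t)W^*)\,dt&=\int\!\!\int\psi((c-r)t)\lambda(x_{32}(r)W^*)\,dr\,dt=\lambda(x_{32}(c)W^*).
\end{align*}
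Thus $\lambda(W)=\lambda(x_{32}(c)W^*)$, and Lemma \ref{lem:LFE} applied to $W^*$ gives the result.
\end{proof}

\section{Summation formulas}

In this section we assume (I). Put $\Psi=U_4-V_3$ and
\[
\Psi_W(h)=\Psi^{Y_2,\psi}(hW)\quad(h\in[GL_2]),\qquad
K_\Pi(W)=\int_{[N_2]}\Psi_W(n)\,\bar\psi(n)\,dn .
\]

\subsection{A reciprocity formula}

\begin{lemma}[cf.\ \cite{JLi}]\label{lem:constant}
For $i\ne j$, the constant term of $U_j-V_i$ along $x_{ij}$ vanishes.
\end{lemma}

\begin{proof}
We may take $(i,j)=(1,4)$. Expand the constant term in characters of the unipotent radical of type $(1,2,1)$. Such a character is a pair $(\xi,\xi')$, with $\xi$ a character of $x_{12}x_{13}$ and $\xi'$ a character of $x_{24}x_{34}$. Both $U_4$ and $V_1$ are invariant under the rational Levi subgroup. So there are three cases to consider: $\xi$ or $\xi'$ is trivial; the character is $\psi(g_{12}+g_{34})$; the character is $\psi(g_{13}+g_{34})$.

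The constant term of $U_4$ along $Y_2$ is zero, and
\[
U_4^{Y_2,\psi}(W)=\sum_{\gamma\in N_2(\Q)\backslash GL_2(\Q)}W(\gamma).
\]
The constant term of this along $x_{13}$ is $\sum_{t_1,t_2\in\Q^\times}W(\diag(t_1,t_2,1,1))$, and the term $(t_1,t_2)$ transforms under $x_{12}(b)$ by $\psi(bt_1/t_2)$. Hence the coefficient of $U_4$ is zero in the first case and $\sum_tW(\diag(t,t,1,1))$ in the second. Applying $\iota$, we find zero and $\sum_tW(\diag(1,1,t^{-1},t^{-1}))$ for $V_1$. The two sums agree because $\omega_\Pi$ is trivial on $\Q^\times$.

In the third case, conjugate by $\sigma$. It is enough to prove that $T=(U_4-V_2)^{R',\psi}$ is zero, where $R'$ is generated by $x_{23},x_{14},x_{24},x_{34}$. The form $T$ is invariant under $x_{13}(\Q)$ and $x_{21}(\Q)$. Since $x_{21}(t)x_{13}(b)x_{21}(-t)=x_{13}(b)x_{23}(tb)$, every Fourier coefficient of $T$ along $x_{13}$ is a translate of the constant one. The constant one vanishes by \eqref{GL1}.
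\end{proof}

\begin{proposition}\label{prop:recip}
$(1)$ The function $\Psi_W$ is cuspidal.

$(2)$ Given matching pairs in $\W_\infty$ and in $\W_f$, we have
\[
K_\Pi(W_\infty\otimes W_f)=K_{\tP}(W_\infty^\dagger\otimes W_f^\dagger).
\]
\end{proposition}

\begin{proof}
Let $R\subset S$ be generated by $x_{12},x_{14},x_{34}$, and put $\theta_\alpha(g)=\psi(\alpha g_{12}+g_{34})$ for $\alpha=0,1$. Expand $\Psi^{R,\theta_\alpha}$ along $x_{32}$. By \eqref{comm} and the invariance of $\Psi$ under $x_{24}(\Q)$, the expansion reads
\[
\Psi^{R,\theta_\alpha}(W)=\sum_{t\in\Q}\Psi^{S,\theta_\alpha}(x_{24}(t)W).
\]
Integration along $x_{24}$ gives
\begin{equation}\label{exchange}
\int_{\Q\backslash\A}\Psi_W(x_{12}(b))\,\bar\psi(\alpha b)\,db=\int_\A\Psi^{S,\theta_\alpha}(x_{24}(t)W)\,dt .
\end{equation}

The four forms $U_2,U_4,V_1,V_3$ are invariant under $S(\Q)$, and $\theta_\alpha$ is trivial on $x_{14}$ and $x_{32}$. Lemma \ref{lem:constant} therefore gives
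\begin{equation}\label{square}
U_4^{S,\theta_\alpha}=V_1^{S,\theta_\alpha},\qquad U_2^{S,\theta_\alpha}=V_3^{S,\theta_\alpha}.
\end{equation}
For $\alpha=0$ the character is also trivial on $x_{12}$, so $V_1^{S,\theta_0}=U_2^{S,\theta_0}$. Hence $\Psi^{S,\theta_0}=0$, and (1) follows from \eqref{exchange}.

Now let $\alpha=1$. The involution $\iota$ preserves $(S,\theta)$ and takes $x_{24}(t)$ to $x_{13}(-t)$. It carries the form $U_4-V_3$ for $\tP$ to the form $V_1-U_2$ for $\Pi$. By \eqref{square}, $(V_1-U_2)^{S,\theta}=\Psi^{S,\theta}$. So \eqref{exchange}, for $\Pi$ and for $\tP$, gives
\[
K_\Pi(W)=\int_\A\Psi^{S,\theta}(x_{24}(t)W)\,dt,\qquad
K_{\tP}(W^\iota)=\int_\A\Psi^{S,\theta}(x_{13}(t)W)\,dt .
\]
Assertion (2) follows on applying the definition of a matching pair over $\R$ and then over $\A_f$.
\end{proof}

\subsection{The spectral expansion}

Fix $W_f\in\W_f$ and a compact open subgroup $K_f\subset GL_2(\A_f)$ fixing it. For each $\tau$ of Maass type, choose an orthonormal basis of $\tau^{K_f}$ whose Whittaker functions are products $W_k'\otimes W'_{\tau,a}$, with $W'_k$ as in \S 2.1 and $a$ in a finite set. For a function $b(s)$ put
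\begin{multline*}
D_{\tau,a}(b)=\frac1{2\pi i}\int_{(C)}Z(s,W_f,W'_{\tau,a})\,b(s)\,ds\\
-\frac1{2\pi i}\int_{(1-C)}Z^\vee(s,W_f,W'_{\tau,a})\,\gamma(s,\Pi_\infty\times\tau_\infty)\,b(s)\,ds .
\end{multline*}

\begin{proposition}\label{prop:spectral}
Assume {\rm (I)} and {\rm (II)}. For $W_\infty\in\W_\infty$ and $h\in GL_2(\A_f)$,
\begin{equation}\label{spectral}
K_\Pi(W_\infty\otimes hW_f)=\sum_{\tau\ \mathrm{Maass}}\ \sum_a\overline{W'_{\tau,a}(h)}\;D_{\tau,a}\bigl(|\det h|^{1-s}B_\tau(s,W_\infty)\bigr).
\end{equation}
Moreover there is a constant $A$ such that, uniformly in $\tau$ and $a$,
\begin{equation}\label{poly}
W'_{\tau,a}(h)\ll(1+|\nu|)^A,\qquad
D_{\tau,a}(b)\ll(1+|\nu|)^A\sup_s\,(1+|s|)^A|b(s)|,
\end{equation}
where the supremum is over the lines $\Re(s)=C$ and $\Re(s)=1-C$.
\end{proposition}

\begin{proof}
Since $\Psi$ is continuous in $W_\infty$ and $\Pi_\infty$ has moderate growth, $\Psi_W$ has uniform moderate growth. Being cuspidal, it decays rapidly on $[GL_2]^1$ with all its derivatives. Its expansion in the conjugates $\bar\varphi$ of an orthonormal basis of cusp forms therefore converges uniformly. The coefficients are given by \eqref{defect}, and by (II) only the $\tau$ of Maass type contribute.

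Take the Whittaker coefficient and sum over the weights $k$ under the integrals in \eqref{defect}. This is permitted, because integration by parts along $SO(2)$ and the centre shows that the archimedean integrals decay rapidly in $k$ and $s$ on the two lines. We get \eqref{spectral} for $h=1$. For general $h$, use the basis translated by $h$ and the relation $Z(s,hW_f,hW')=|\det h|^{1-s}Z(s,W_f,W')$, which also holds for $Z^\vee$.

To prove \eqref{poly}, fix $\xi\in C_c^\infty(\R^\times)$ with $\xi(1)=1$. Let $\varphi\in\tau$ have archimedean Kirillov function $\xi$ and finite Whittaker function $W'_{\tau,a}$. The Lie algebra acts in the Kirillov model by differential operators whose coefficients are polynomials in $\nu$. So the Sobolev norms of $\varphi$ are polynomially bounded in $\nu$, and so is $\sup|\varphi|$, as $\varphi$ is a cusp form of fixed level. Since $|W'_{\tau,a}(h)|\leq\sup|\varphi|$, the first estimate follows. The second follows from the first, the absolute convergence of the zeta integrals, and Stirling's formula for the gamma factor.
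\end{proof}

\section{Converse theorems}

\subsection{Statement of the converse theorems}

\begin{theorem}\label{thm:transfer}
Assume {\rm (I)} and {\rm (II)}, and let $\tau$ be of Maass type with $\tau_\infty=\chi_1\boxplus\chi_2$. Then $\Lambda(s,\Pi\times\tau)$ and $\Lambda(s,\tP\times\tilde\tau)$ continue meromorphically to $\C$ and satisfy \eqref{FE}. They have finitely many poles and are bounded in vertical strips away from these poles.

If $s_0$ is a pole of $\Lambda(s,\Pi\times\tau)$ with $\Re(s_0)\geq\frac12$, then $s_0$ is a pole of $L(1-s,\tP_\infty\otimes\chi_i^{-1})$ for both $i=1$ and $i=2$. In particular $\Re(s_0)\geq1$.
\end{theorem}

\begin{theorem}\label{thm:converse}
Assume {\rm (I)} and {\rm (II)}, and that every $\Pi_v$ is tempered. Then one of the following holds.
\begin{enumerate}
\def\labelenumi{(\alph{enumi})}
\item $\Pi$ is a cuspidal automorphic representation.
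\item There are unitary cuspidal representations $\pi_1,\pi_2$ of $GL_2(\A)$, of Maass type up to a twist by $|\det|^{it}$, with $\Pi_v\cong\pi_{1,v}\boxplus\pi_{2,v}$ for almost all $v$.
\end{enumerate}
If the Langlands parameter of $\Pi_\infty$ has no one-dimensional constituent, then {\rm (a)} holds.
\end{theorem}

\begin{theorem}\label{thm:seven}
There is a set $E$ of at most seven numbers, depending only on $\Pi_\infty$, with the following property. If {\rm (I)} and {\rm (II)} hold, and the twists of Maass type with $\frac14-\nu^2\in E$ are nice, then $\P\!\!\!\!\phantom{i}$\ignorespaces
\end{theorem}
\vspace{-2.2ex}
\noindent{\it the representation $\Pi$ is cuspidal automorphic.}

\subsection{Proof of Theorem \ref{thm:transfer}}

The hypotheses are symmetric in $\Pi$ and $\tP$, so we may prove the assertions for $\Lambda(s,\tP\times\tau)$. In Steps 1--3, estimates in $s$ refer to the lines $\Re(s)=C$ and $\Re(s)=1-C$, and $N$ is an arbitrarily large integer.

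Let $Q(z)$ be a polynomial whose zeros, with multiplicity, are the poles of $L(z,\tP_\infty)L(z,\tP_\infty\otimes\sgn)$ in $\Re(z)\geq-C$. Since $\Pi_\infty$ is tempered, they lie in $\Re(z)\leq0$. Take $f_0\in C_c^\infty(\R_{<0})$, and define $f\in C_c^\infty(\R_{<0})$ by
\[
\hat f(1-z,1)=Q(z)\,\hat f_0(1-z,1);
\]
thus $f$ is obtained from $f_0$ by a differential operator. For $\chi\in\{1,\sgn\}$ the function
\[
M(z,\chi)=\gamma(1-z,\Pi_\infty\otimes\chi)\,\hat f(1-z,\chi)
\]
is holomorphic for $\Re(z)\geq-C$ and decays rapidly in vertical strips.

Take $g\in C_c^\infty(\R_{>0})$ and put $\tilde g(s)=\int g(c)c^{2s-2}d^\times c$. For $Y\geq1$, Lemmas \ref{lem:exist} and \ref{lem:match} give a matching pair $(W_Y,W_Y^*)$ in $\W_\infty$ with
\[
F_{W_Y}(y,c)=f(y/Y)\,g(c/\sqrt Y).
\]
We need no bound for these vectors, since \eqref{spectral} depends on them only through their orbital integrals.

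\medskip
{\it Step 1. For every $W_f\in\W_f$ we have $K_\Pi(W_Y\otimes W_f)\ll Y^{-N}$.}

As $f$ is supported on the negative axis, $\hat f(z,\sgn)=-\hat f(z,1)$. So the sum over $\eta$ in \eqref{parseval} produces
\begin{align*}
H_\tau(u)&=\frac12\sum_{\eta=0,1}G_{\eta+\eta_1}(u-\nu)G_{\eta+\eta_2}(u+\nu)\\
&=(2\pi)^{-2u}\,\Gamma(u-\nu)\Gamma(u+\nu)\bigl(e^{\pi iu}+\omega(-1)e^{-\pi iu}\bigr).
\end{align*}
The terms containing $e^{\pm\pi i\nu}$ have cancelled, which is the reason for our choice of sign. By Lemma \ref{lem:bessel}, after moving the contour to the right,
\[
B_\tau(s,W_Y)=\pm\frac{Y^{2s-5/2}\,\tilde g(s)}{2\pi i}\int_{(N)}H_\tau(u)\,\hat f(s-u,1)\,Y^{-u}\,du .
\]
This holds for all $s$ by continuation. On $\Re(u)=N$, Stirling's formula gives
\[
H_\tau(u)\ll(1+|u|+|\nu|)^{2N}\exp\bigl(-\pi\max(0,|\Im\nu|-|\Im u|)\bigr),
\]
while $\tilde g(s)\hat f(s-u,1)$ decays rapidly in $(s,u)$. Hence
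\[
B_\tau(s,W_Y)\ll Y^{2C-N}(1+|s|+|\nu|)^{-N}.
\]
The claim follows from Proposition \ref{prop:spectral} and the bound for the number of Maass forms.

\medskip
{\it Step 2. Asymptotics of $B_\tau(s,W_Y^\dagger)$.}

By Proposition \ref{prop:hankel},
\[
\hat F_{W_Y^\dagger}(z,\chi;-c)=\pm\, g(c/\sqrt Y)\,Y^{-z-1/2}\,M(z,\chi).
\]
Lemma \ref{lem:bessel} for $\tP$ and \eqref{parseval} now give
\begin{multline*}
Y^{3/2}B_\tau(s,W_Y^\dagger)\\
=\frac{\tilde g(s)}{4\pi i}\sum_{\eta=0,1}\pm\int_{(1/2)}G_{\eta+\eta_1}(u-\nu)G_{\eta+\eta_2}(u+\nu)\,M(s-u,\omega\,\sgn^\eta)\,Y^u\,du,
\end{multline*}
first for large $\Re(s)$, and by continuation for $\Re(s)\geq1-C$.

Move the contour to $\Re(u)=-N-\frac12$. No pole of $M$ is crossed. On the new line the product of the two factors $G$ is $O((1+|\nu|)^{-N})$, since one of $|\Im(u\pm\nu)|$ is at least $|\Im\nu|$. The residues at $u=\pm\nu-j$ with $1\leq j\leq N$ are $O(Y^{-1/2})$. They decay rapidly in $(s,\nu)$ because of the factor $\tilde g(s)M(s\mp\nu+j,\cdot)$. These bounds are uniform over the $\tau$ of a fixed level, only finitely many of which have $|\nu|\leq1$.

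There remain the poles at $u=\pm\nu$. Put
\[
b_{\tau,i}(s)=\tilde g(s)\,M(s+\nu_i,\sgn^{\eta_i})\qquad(i=1,2),
\]
which is $O((1+|s|+|\nu|)^{-N})$. Up to an error $O(Y^{-1/2}(1+|s|+|\nu|)^{-N})$, we obtain
\begin{equation}\label{asymp}
Y^{3/2}B_\tau(s,W_Y^\dagger)=
\begin{cases}
\sum_{i=1,2}\kappa_{\tau,i}\,Y^{-\nu_i}\,b_{\tau,i}(s)&(\nu\neq0),\\[2pt]
\kappa_\tau(\log Y)\,b_{\tau,1}(s)+b'_\tau(s)&(\nu=0).
\end{cases}
\end{equation}
Here $\kappa_{\tau,i}=\pm G_{\eta_1+\eta_2}(-2\nu_i)\ne0$. In the second case $\chi_1=\chi_2$, so the pole at $u=0$ is double, $\kappa_\tau=\pm2$, and $b_{\tau,1}=b_{\tau,2}$. The function $b'_\tau$ decays rapidly and does not depend on $Y$.

\medskip
{\it Step 3. Separation of the Maass forms.}

From now on $W_f$ denotes an arbitrary finite Whittaker function for $\tP$, and $D_{\tau,a}$ is formed with $\tP$ and $W_f$. We claim that
\begin{equation}\label{vanish}
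D_{\tau,a}(b_{\tau,i})=0\qquad\text{for all }\tau,\ a,\ i,\ f_0,\ g .
\end{equation}

Let $h\in GL_2(\A_f)$. By Lemma \ref{lem:match}, $hW_f$ is the vector $W^\dagger$ of a matching pair over $\A_f$. So Proposition \ref{prop:recip}~(2) and Step 1 give $K_{\tP}(W_Y^\dagger\otimes hW_f)\ll Y^{-N}$. Inserting \eqref{asymp} in \eqref{spectral} and using \eqref{poly}, we get a relation
\[
c'\log Y+\sum_\mu c_\mu Y^{\mu}=O(Y^{-1/2})\qquad(Y\geq1).
\]
Here $\mu$ runs over the discrete set of the numbers $\pm\nu$, and $\sum|c_\mu|<\infty$. Integrating against $Y^{-w-1}dY$, we see that $c'/w^2+\sum c_\mu/(w-\mu)$ is holomorphic for $\Re(w)>-\frac12$. Since $|\Re\mu|\leq7/64$, all the coefficients vanish.

A dilation of $g$ multiplies $\tilde g(s)$ by $x^{s-1}$ for an arbitrary $x>0$, so the factor $|\det h|^{1-s}$ in \eqref{spectral} can be removed. For $\mu\neq0$ we are left with
\[
\sum_{(\tau,i):\ \nu_i=-\mu}\ \sum_a\kappa_{\tau,i}\,\overline{W'_{\tau,a}(h)}\,D_{\tau,a}(b_{\tau,i})=0\qquad(h\in GL_2(\A_f)).
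\]
The sum is finite, and each $\tau$ occurs with at most one $i$. By strong multiplicity one, the finite parts of distinct $\tau$ are inequivalent, so the functions $W'_{\tau,a}$ are linearly independent. This proves \eqref{vanish} for $\nu\ne0$. For $\nu=0$ we use $c'=0$ in the same way.

\medskip
{\it Step 4. Continuation and functional equation.}

Fix $\tau$ and $i$. Write $L(s)=L(s,\tP\times\tau)$ and
\[
L^\vee(s)=\varepsilon(s,\tP\times\tau)\,\frac{\Lambda(1-s,\Pi\times\tilde\tau)}{L(s,\tP_\infty\times\tau_\infty)} .
\]
The function $L(s)$ is a finite sum of integrals $Z(s,W_f,W'_f)$ over $\A_f$. By the local functional equations, the corresponding sum of the integrals $Z^\vee$, multiplied by $\gamma(s,\tP_\infty\times\tau_\infty)$, is $L^\vee(s)$. Since $W_f$ is arbitrary and $K_f$ may be arbitrarily small, \eqref{vanish} gives
\begin{equation}\label{final}
\int_{(C)}L(s)\,m_i(s)\,\phi(s)\,ds=\int_{(1-C)}L^\vee(s)\,m_i(s)\,\phi(s)\,ds,
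\end{equation}
where $\phi(s)=\tilde g(s)\hat f_0(1-s-\nu_i,1)$ and
\[
m_i(s)=Q(s+\nu_i)\,\frac{L(s,\tP_\infty\otimes\chi_i)}{L(1-s,\Pi_\infty\otimes\chi_i^{-1})} .
\]

The functions $Lm_i$ and $L^\vee m_i$ grow at most polynomially on their lines. Let $f_0$ tend to the unit mass at $-1$, and then let $g$ run through smooth truncations of a Gaussian in $\log c$. We obtain \eqref{final} for $\phi(s)=e^{s^2}x^{-s}$ and every $x>0$. The common value of the two sides is $O(\min(x^{-C},x^{C-1}))$. Its Mellin transform in $x$, divided by $2\pi i$, is thus holomorphic on $1-C<\Re(s)<C$ and bounded on closed substrips. It equals $L(s)m_i(s)e^{s^2}$ for $C_0<\Re(s)<C$, and $L^\vee(s)m_i(s)e^{s^2}$ for $1-C<\Re(s)<1-C_0$.

Hence $L(s)$ continues meromorphically and equals $L^\vee(s)$, which is the functional equation. For large $|\Im(s)|$ the function $1/m_i$ is polynomially bounded in the strip. So $L(s)$ has finite order there, and the Phragm\'en--Lindel\"of principle gives polynomial growth.

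In $\Re(s)\geq\frac12$, the factor $L(s,\tP_\infty\times\tau_\infty)$ has no pole and $Q(s+\nu_i)$ has no zero. A pole of $\Lambda(s,\tP\times\tau)$ in this half plane must therefore be one of the finitely many poles of $L(1-s,\Pi_\infty\otimes\chi_i^{-1})$ with $\Re(s)\leq C$. This holds for both $i$, and temperedness gives $\Re(s_0)\geq1+|\Re\nu|$. The half plane $\Re(s)\leq\frac12$ is covered by the functional equation and the same result for $\Pi\times\tilde\tau$. \qed

\subsection{Proofs of Theorems \ref{thm:converse} and \ref{thm:seven}}

\begin{proof}[Proof of Theorem \ref{thm:converse}]
Since $\Pi$ is tempered, the Rankin--Selberg bound for $\tau$ shows that $L(s,\Pi\times\tau)$ converges absolutely for $\Re(s)>1$. Also $L(s,\tP\times\tilde\tau)=\overline{L(\bar s,\Pi\times\tau)}$. By Theorem \ref{thm:transfer}, a twist of Maass type is therefore nice unless $L(s,\Pi\times\tau)$ has a pole on $\Re(s)=1$. Call such a $\tau$ {\it exceptional}. If there is no exceptional $\tau$, Theorem \ref{thm:CPS} gives (a).

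Suppose that the parameter of $\Pi_\infty$ has no one-dimensional constituent. Then the poles of $L(z,\tP_\infty\otimes\sgn^\eta)$ lie in $\Re(z)\leq-\frac12$, and the possible poles in Theorem \ref{thm:transfer} have $\Re(s_0)\geq\frac32$. So there is no exceptional $\tau$, which proves the last assertion.

In general, let $\tau_1,\dots,\tau_r$ be distinct and exceptional, with poles at $1+it_1,\dots,1+it_r$. At unramified primes, let $\alpha(p)$ and $\beta_j(p)$ be the traces of the Satake parameters of $\Pi$ and $\tau_j\otimes|\det|^{it_j}$. Put $\ell=\log(1/(x-1))$ and let $x\to1^+$. Higher prime powers contribute $O(1)$ to the logarithms of the Euler products, by \cite[Appendix 2]{Kim}. So the poles, together with Rankin--Selberg theory for $GL(2)$ (\cite{JS}, \cite{Sh}), give
\[
\Re\sum_p\frac{\alpha(p)\beta_j(p)}{p^x}\geq\ell+O(1),\qquad
\sum_p\frac{\beta_j(p)\overline{\beta_{j'}(p)}}{p^x}=\delta_{jj'}\,\ell+O(1).
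\]
Sum the first relation over $j$, and apply the Cauchy--Schwarz inequality with $|\alpha(p)|\leq4$. We get $r\leq4\sqrt r$. Thus there are at most $16$ exceptional representations.

Assume that there is at least one. Fix a prime $p$ and a Dirichlet character $\chi$ such that $\chi_p^2$ is more highly ramified than the central character of any exceptional representation. If $\tau_p$ is unramified, then $\tau\otimes\chi$ is not exceptional. So Theorem \ref{thm:CPS} applies to $\Pi\otimes\chi$ with $\Sigma=\{p\}$, and $\Pi$ agrees outside $p$ with an automorphic representation. By \cite{La}, $\Pi$ agrees almost everywhere with $\pi_1\boxplus\dots\boxplus\pi_n$ for some cuspidal representations $\pi_j$. These are unitary, because the Satake parameters of $\Pi$ have absolute value $1$.

By \cite{JS} and \cite{Sh}, $L(s,\Pi\times\tau)$ then has a pole on $\Re(s)=1$ exactly when $\tilde\tau$ is one of the $\pi_j$ up to a twist by $|\det|^{it}$. Hence some $\pi_j$ is of Maass type. By (I) and (II), none is a character or a holomorphic form. The degrees add up to $4$, so (b) holds.
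\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:seven}]
The poles of $L(z,\tP_\infty)$ and $L(z,\tP_\infty\otimes\sgn)$ have real parts in $\frac12\Z$, and their imaginary parts take at most four values $t_1,\dots,t_4$. If $\Lambda(s,\Pi\times\tau)$ has a pole, then Theorem \ref{thm:transfer}, for $\Pi$ or for $\tP$, shows that $2\nu\in\frac12\Z+i(t_j-t_{j'})$ for some $j,j'$. Since $|\Re\nu|<\frac14$, this forces
\[
\tfrac14-\nu^2=\tfrac14\bigl(1+(t_j-t_{j'})^2\bigr).
\]
Let $E$ be the set of these numbers. Then all twists are nice, and Theorem \ref{thm:CPS} applies.
\end{proof}

\section{Automorphy of Hasse--Weil $L$-functions of degree four}

Let $r=(r_v)$ be a family of four-dimensional Frobenius semisimple Weil--Deligne representations, one for each place of $\Q$, almost all unramified, whose determinants form an idele class character. We call $r$ {\it pure\/} if every $r_p$ is pure of weight $0$ and $r_\infty$ is bounded. After normalization, a pure motive of rank four gives such a family whenever its local representations are independent of $\ell$ and satisfy the weight-monodromy conjecture.

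For a holomorphic newform $f$, let $\rho_f$ be its Galois representation, also normalized to weight $0$. The $L$-functions and $\varepsilon$-factors of $r\otimes\chi$ and $r\otimes\rho_f$ are defined on the Galois side, without reference to automorphy. We say that $r$ satisfies (HW) if these $L$-functions are nice for all Dirichlet characters $\chi$ and all holomorphic cuspidal newforms $f$. For an absolutely irreducible motive of rank four, (HW) is part of the Hasse--Weil conjecture, since none of these tensor products contains a one-dimensional constituent.

\begin{theorem}\label{thm:HW}
Let $r$ be pure and satisfy {\rm (HW)}. Then $r$ corresponds at almost all places to an automorphic representation of $GL_4(\A)$. If $r_\infty$ has no one-dimensional constituent, as for a motive of odd weight, then $r$ corresponds at every place to a cuspidal automorphic representation.
\end{theorem}

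\begin{proof}
Let $\Pi_v$ correspond to $r_v$ under the local Langlands correspondence. It is tempered (\cite[Lemma 1.4]{TY}), hence generic. The correspondence preserves $L$- and $\varepsilon$-factors of pairs, and the representation generated by $f$ corresponds to $\rho_f$ at every place (\cite{Ca}, \cite{DS}). So (HW) is the conjunction of (I) and (II), and Theorem \ref{thm:converse} applies.
\end{proof}

\begin{corollary}
Let $A$ be an abelian surface over $\Q$ such that $H^1(A)$ satisfies {\rm (HW)}. Then there is a cuspidal automorphic representation $\Pi$ of $GL_4(\A)$ with $L(s+\frac12,A)=L(s,\Pi)$.
\end{corollary}

\begin{proof}
The local representations attached to $H^1(A)$ are pure and independent of $\ell$ (\cite[Expos\'e IX]{SGA}), and the weight is odd.
\end{proof}

By Faltings' theorem, $H^1(A)$ is absolutely irreducible when $\mathrm{End}_\Q(A)=\Z$. Thus the Hasse--Weil conjecture implies the modularity of all such surfaces. Unconditionally, they are known to be potentially modular \cite{BCGP}.

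\begin{corollary}
An irreducible four-dimensional Artin representation $\rho$ of $\mathrm{Gal}(\overline\Q/\Q)$ satisfying {\rm (HW)} corresponds to a cuspidal automorphic representation of $GL_4(\A)$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:converse} as above. In case (b), $L(s,\rho\otimes\rho^\vee)$ would have a pole of order at least $2$ at $s=1$. The pole is simple because $\rho$ is irreducible.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BLM} V.~Blomer, X.~Li and S.~D.~Miller, A spectral reciprocity formula and non-vanishing for $L$-functions on $GL(4)\times GL(2)$, {\it J. Number Theory} {\bf 205} (2019).
\bibitem{BK} A.~R.~Booker and M.~Krishnamurthy, A converse theorem for $GL(n)$, {\it Adv. Math.} {\bf 296} (2016).
\bibitem{BLZ} A.~R.~Booker, M.~Lee and N.~Zubrilina, Towards a twistless converse theorem, arXiv:2611.07921.
\bibitem{BCGP} G.~Boxer, F.~Calegari, T.~Gee and V.~Pilloni, Abelian surfaces over totally real fields are potentially modular, {\it Publ. Math. IH\'ES} {\bf 134} (2021).
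\bibitem{Ca} H.~Carayol, Sur les repr\'esentations $\ell$-adiques associ\'ees aux formes modulaires de Hilbert, {\it Ann. Sci. \'ENS} {\bf 19} (1986).
\bibitem{CPS90} J.~W.~Cogdell and I.~I.~Piatetski-Shapiro, {\it The arithmetic and spectral analysis of Poincar\'e series}, Academic Press, 1990.
\bibitem{CPS99} J.~W.~Cogdell and I.~I.~Piatetski-Shapiro, Converse theorems for $GL_n$, II, {\it J. Reine Angew. Math.} {\bf 507} (1999).
\bibitem{DS} P.~Deligne and J.-P.~Serre, Formes modulaires de poids $1$, {\it Ann. Sci. \'ENS} {\bf 7} (1974).
\bibitem{DM} J.~Dixmier and P.~Malliavin, Factorisations de fonctions et de vecteurs ind\'efiniment diff\'erentiables, {\it Bull. Sci. Math.} {\bf 102} (1978).
\bibitem{GRS} D.~Ginzburg, S.~Rallis and D.~Soudry, {\it The descent map from automorphic representations of $GL(n)$ to classical groups}, World Scientific, 2011.
\bibitem{SGA} A.~Grothendieck, {\it Groupes de monodromie en g\'eom\'etrie alg\'ebrique (SGA 7 I)}, Lecture Notes in Math. {\bf 288}, 1972.
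\bibitem{ILS} H.~Iwaniec, W.~Luo and P.~Sarnak, Low lying zeros of families of $L$-functions, {\it Publ. Math. IH\'ES} {\bf 91} (2000).
\bibitem{Jac09} H.~Jacquet, Archimedean Rankin--Selberg integrals, {\it Contemp. Math.} {\bf 489} (2009).
\bibitem{Jac10} H.~Jacquet, Distinction by the quasi-split unitary group, {\it Israel J. Math.} {\bf 178} (2010).
\bibitem{JL} H.~Jacquet and R.~P.~Langlands, {\it Automorphic forms on $GL(2)$}, Lecture Notes in Math. {\bf 114}, 1970.
\bibitem{JLi} H.~Jacquet and B.~Liu, A remark on a converse theorem of Cogdell and Piatetski-Shapiro, arXiv:1604.02033.
\bibitem{JPSS79} H.~Jacquet, I.~I.~Piatetski-Shapiro and J.~Shalika, Automorphic forms on $GL(3)$, I, II, {\it Ann. of Math.} {\bf 109} (1979).
\bibitem{JPSS83} H.~Jacquet, I.~I.~Piatetski-Shapiro and J.~Shalika, Rankin--Selberg convolutions, {\it Amer. J. Math.} {\bf 105} (1983).
\bibitem{JS} H.~Jacquet and J.~Shalika, On Euler products and the classification of automorphic representations, I, II, {\it Amer. J. Math.} {\bf 103} (1981).
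\bibitem{Kim} H.~Kim, Functoriality for the exterior square of $GL_4$ and the symmetric fourth of $GL_2$, with appendices by D.~Ramakrishnan and by H.~Kim and P.~Sarnak, {\it J. Amer. Math. Soc.} {\bf 16} (2003).
\bibitem{La} R.~P.~Langlands, On the notion of an automorphic representation, {\it Proc. Sympos. Pure Math.} {\bf 33}, Part 1 (1979).
\bibitem{LZ} S.~Li and P.~Zhang, A converse theorem for $GL(2)$ with unramified twists, arXiv:2612.25674.
\bibitem{MZ} S.~D.~Miller and F.~Zhou, The balanced Voronoi formulas for $GL(n)$, {\it Int. Math. Res. Not.} (2019).
\bibitem{MSSU} T.~Miyazaki, F.~Sato, K.~Sugiyama and T.~Ueno, Converse theorems for automorphic distributions and Maass forms of level $N$, arXiv:1905.04909.
\bibitem{Qi} Z.~Qi, Theory of fundamental Bessel functions of high rank, {\it Mem. Amer. Math. Soc.} {\bf 267} (2020).
\bibitem{Sh} F.~Shahidi, On certain $L$-functions, {\it Amer. J. Math.} {\bf 103} (1981).
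\bibitem{TY} R.~Taylor and T.~Yoshida, Compatibility of local and global Langlands correspondences, {\it J. Amer. Math. Soc.} {\bf 20} (2007).
\bibitem{Weil} A.~Weil, \"Uber die Bestimmung Dirichletscher Reihen durch Funktionalgleichungen, {\it Math. Ann.} {\bf 168} (1967).
\end{thebibliography}

\end{document}
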